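\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\se}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The decay threshold for absolutely continuous spectrum]
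{The decay threshold for the absolutely continuous spectrum of Dirac and Schr\"odinger operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Hermitian potential of size $o(|x|^{-1}\log\log|x|)$ leaves the absolutely continuous part of the Dirac operator in the plane unchanged. No smallness, smoothness, sign or oscillation is assumed; in particular, all potentials of Coulomb size are covered. The same is true for the Schr\"odinger operator. The double logarithm is the actual threshold: if it is raised to any power greater than one, the absolutely continuous spectrum may be empty.
\end{abstract}

\maketitle

\section{Introduction}

The effect of a slowly decaying potential on the continuous spectrum is well understood only in one dimension. For Dirac operators on the line with integrable, not necessarily Hermitian, potentials, Cuenin, Laptev and Tretter \cite{CLT} bounded the Birman--Schwinger operator up to the real axis. Their estimates for slower decay degenerate at the essential spectrum, and they leave higher dimensions open. For Hermitian potentials on the line, the absolutely continuous spectrum survives throughout the class $L^2$, see \cite{CK,Re,DK,De04}.

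When slow decay and higher dimension occur together, little is known even in the Hermitian case. The classical theory \cite{Ag} covers potentials of size $|x|^{-1-\eps}$. The positive results for decay $|x|^{-1}$ or slower that we are aware of use additional structure, such as derivative bounds \cite{Pe}, oscillation \cite{LNS} or randomness \cite{Bo}; see the survey \cite{De12}. Simon \cite[Problem 8]{Si00} conjectured that $\int |x|^{1-d}|V|^2\rd x<\infty$ suffices in $\R^d$. This was recently disproved by Becker and Yang \cite{BY}, whose theorem gives no pointwise rate of decay. It leaves open which bounds on the size of $V$ guarantee absolutely continuous spectrum.

In this paper we answer this question in the plane. We consider $H=H_0+V$ with $V$ bounded, measurable and Hermitian, where $D=-\I\nabla$, $m\ge0$, and
\begin{equation}\label{H0}
H_0=\sigma_1D_1+\sigma_2D_2+m\sigma_3\ \text{ in }L^2(\R^2)\otimes\C^2
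\qquad\text{or}\qquad H_0=-\Delta\ \text{ in }L^2(\R^2).
\end{equation}
Our main result, Theorem \ref{thm1}, states that if
\begin{equation}\label{decay}
\|V(x)\|=o\Big(\frac{\log\log|x|}{|x|}\Big),\qquad |x|\to\infty,
\end{equation}
then the absolutely continuous part of $H$ is unitarily equivalent to $H_0$. This appears to be new already for $\|V(x)\|\le C/|x|$, the scale invariant bound for Dirac operators. Theorem \ref{thm2} shows that $\log\log|x|$ cannot be replaced by $(\log\log|x|)^a$ for any $a>1$.

Our proof is based on a rigidity property. Apart from a small set of energies, a weak bounded potential deflects only rays whose momentum $p$ satisfies $p\cdot X=\pm\frac12$ for one of a few Killing fields $X$. A wave made of such rays consists of two coupled beams. If the potential has size $M/|x|$, it cannot hold the two beams together: they leak at a rate at least $\e^{-CM}$ per dyadic scale. Hence a wave coming from the origin is eventually not deflected, as long as $M$ is small compared to $\log j$ on the $j$-th scale. This is condition \eqref{decay}. The idea of studying a one-way evolution equation for generic values of the wave number is due to Denisov \cite{De12,De24}.

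The paper is organized as follows. In Section \ref{s2} we deduce the main theorem from an estimate for the one-way evolution, Proposition \ref{key}. Section \ref{s3} establishes sharpness. In Section \ref{s4} we prove the rigidity property, and in Section \ref{s5} we prove Proposition \ref{key}.

We use the following notation. We write $x=(t,y)$, $x^\perp=(-y,t)$, $\xi\wedge x=\xi^\perp\cdot x$, $\T=\R/2\pi\Z$ and $\om=(\cos\theta,\sin\theta)$, and likewise $\om'$ for $\theta'$. We fix a compact interval $K\subset(0,\infty)$ and parametrize the energy by $\lambda=\pm\sqrt{k^2+m^2}$, with a fixed sign, or by $\lambda=k^2$. For a family of vectors or operators depending on $k$,
\[
\|F\|_K:=\Big(\int_K\|F_k\|^2\rd k\Big)^{1/2}.
\]
We put $N_k(D)=H_0+\lambda$, $\gamma_k=2\lambda$ in the Dirac case, and $N_k=\gamma_k=1$ in the Schr\"odinger case. Then $N_k(k\om)=\gamma_k\se\se^*$ with a smooth unit vector $\se=\se(k,\theta)$. Let
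\[
R_0=R_0(k):=N_k(D)(-\Delta-k^2-\I0)^{-1},\qquad
\F_k^0g(\theta):=\se^*\!\int\e^{-\I kx\cdot\om}g(x)\rd x .
\]

We shall need some standard facts of short-range scattering theory \cite{Ag,BH,RS}. For $R\ge1$ and $i=0,1$,
\begin{equation}\label{free}
\|\langle x/R\rangle^{-2}\partial_k^iR_0\langle x/R\rangle^{-2}\|\lesssim R^{1+i},\qquad
\|\F^0_k\langle x/R\rangle^{-2}\|\lesssim R^{1/2}.
\end{equation}
If $V$ has compact support, then $I+VR_0$ is invertible in $\langle x\rangle^{-2}L^2$. For $f$ in this space, the spectral measure of $f$ for $H$ is given on $\lambda(K)$ by
\begin{equation}\label{density}
c(k)\|\F_kf\|^2_{L^2(\T)}\rd k,\qquad \F_k:=\F_k^0(I+VR_0)^{-1},
\end{equation}
where $c>0$ is continuous and independent of $V$. Moreover, $\F_k(H-\lambda)u=0$ for compactly supported $u$ in the domain of $H$.

\section{Potentials of almost Coulomb decay}\label{s2}

In this section we prove the main result, postponing the proof of one estimate to Sections \ref{s4} and \ref{s5}.

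\begin{theorem}\label{thm1}
Let $H_0$ be one of the operators \eqref{H0}, and let $V$ be a bounded measurable Hermitian potential satisfying \eqref{decay}. Then the absolutely continuous spectrum of $H=H_0+V$ has infinite multiplicity at almost every point of $\sigma(H_0)$. In particular, the absolutely continuous part of $H$ is unitarily equivalent to $H_0$.
\end{theorem}

We shall construct approximate solutions of $(H-\lambda)u=f$. The following lemma controls their errors, which depend on $k$.

\begin{lemma}\label{err}
Let $V$ have compact support and let $F\in C^1(K;\langle x\rangle^{-2}L^2)$. Then, for all $S\ge1$ and with a constant independent of $V$,
\[
\|\F_kF_k\|_K\lesssim S^{1/2}\|F\|_K+S^{-1/2}\|\partial_kF\|_K ,
\]
where the norms on the right are unweighted.
\end{lemma}

\begin{proof}
Expand $F$ in a cosine series on $K$, with coefficients $F^{(n)}$. By \eqref{density} we have $\|\F_kF^{(n)}\|_K\lesssim\|F^{(n)}\|$. Now estimate $\sum_n\|F^{(n)}\|$ by the Cauchy--Schwarz inequality, separately for $n\le S$ and $n>S$.
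\end{proof}

At distance $R$ from the origin we use the small parameter $h=1/R$, and we put
\[
L:=\log(1/h),\qquad t_0:=\exp(-L^{1/10}).
\]
The letter $\La$ stands for a power $L^C$. The exponent may change from line to line, and it depends only on the exponents in the hypotheses and on parameters already chosen.

\begin{definition}
A \emph{Born operator} is a family $T=T_k$ of operators in $L^2(\T)$ with kernel
\begin{equation}\label{born}
h^{-1}b(k,\theta,\theta')\int W(x)\,\e^{-\I kx\cdot(\om-\om')/h}\rd x .
\end{equation}
The scalar potential $W$ is independent of $k$, is supported in $|x|\le10$, and has $\|W\|_2\le\La$. The amplitude $b$ is defined for $k$ in a neighbourhood of $K$, satisfies $|\partial^\alpha b|\le C_\alpha h^{-|\alpha|/4}$, and vanishes for $|\om+\om'|\le1/\La$. We call $T$ \emph{transversal} if in addition $|W|\le\La$ and $b=0$ for $|\om-\om'|\le1/\La$.
\end{definition}

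Put $\xi=k(\om-\om')$ and $\tau=\frac k2|\om+\om'|=(k^2-|\xi|^2/4)^{1/2}$. Then
\begin{equation}\label{kin}
k\om=\tfrac12\xi\pm\tau\,\xi^\perp/|\xi|,\qquad k\om'=-\tfrac12\xi\pm\tau\,\xi^\perp/|\xi| .
\end{equation}
The map $(\theta,\theta')\mapsto\xi$ has Jacobian $|\xi|\tau$. Hence every kernel \eqref{born} with bounded $b$ satisfies
\begin{equation}\label{HS}
\|T\|_{\rm HS}^2\lesssim\int\frac{|\widehat W(\xi)|^2}{|\xi|\,\tau}\rd\xi .
\end{equation}
Here $\widehat W$ is the unitary semiclassical Fourier transform, and we integrate over the image of the support of $b$.

Next, let $W$ be a Hermitian matrix potential, and let $0\le\chi_t(\theta)\le1$ be smooth cutoffs supported in $|\theta|\le1/5$. The \emph{one-way evolution} is the unitary evolution
\begin{equation}\label{oneway}
\I\,\partial_ta=\V(t)a
\end{equation}
in $L^2(\T)$, where $\V(t)$ has the kernel
\[
\frac{\gamma_k}{4\pi h}\,\chi_t(\theta)\chi_t(\theta')\int \se(k,\theta)^*W(t,y)\se(k,\theta')\,\e^{-\I kx\cdot(\om-\om')/h}\rd y .
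\]
The substitution $\eta=k\sin\theta$ shows that
\[
\Gamma_ta(y):=\Big(\frac k{2\pi h}\Big)^{1/2}\int\e^{\I kx\cdot\om/h}(\cos\theta)^{1/2}a(\theta)\rd\theta
\]
is an isometry from $L^2(-\frac\pi2,\frac\pi2)$ into $L^2(\R)$. It turns functions of $\theta$ into Fourier multipliers. If $B$ is the multiplier with symbol $\chi_t(\cos\theta)^{-1/2}\se$, then
\begin{equation}\label{Vform}
\V(t)=\frac{\gamma_k}{2k}\,\Gamma_t^*B^*W(t,\cdot)B\,\Gamma_t,\qquad\|\V(t)\|\lesssim\|W(t,\cdot)\|_\infty .
\end{equation}

The next proposition says that a wave which starts near the origin is hardly deflected at time $t_1\approx1$, on average over $k$.

\begin{proposition}\label{key}
There is $\eps_0=\eps_0(K,m)>0$ with the following property. Assume that
\begin{itemize}
\item[\rm i)] $W$ is supported in $\{t_0\le t\le2,\ |y|\le4t\}$, and $\|W(x)\|\le M/t$ with $M=\eps_0\log L$;
\item[\rm ii)] $\chi_t$ is piecewise constant in $t$ with at most $\La$ jumps, and $|\partial_\theta^i\chi_t|\le C_i\La^i$;
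\item[\rm iii)] $a=a_k(t)$ solves \eqref{oneway}, is supported in $|\theta|\le1/5$, and satisfies $\|a\|\le1$ and $\|h\partial_\theta a(t_0)\|\le t_0$;
\item[\rm iv)] $T$ is a transversal Born operator whose potential vanishes for $|x|<1$ and whose amplitude is supported in $|\theta'|\le1/4$.
\end{itemize}
Then $\|Ta(t_1)\|_K=O(L^{-\infty})$ for $1\le t_1\le2$, uniformly in these data.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Birman's theorem \cite[Theorem XI.10]{RS}, changing $V$ on a compact set does not change the absolutely continuous part of $H$. We may thus assume that $V=0$ for $|x|\le2^{j_0+2}$, with $j_0$ as large as we wish. Let $f$ have a smooth Fourier transform with compact support in the sector $|\arg\xi|<1/20$. We shall prove:
\begin{itemize}
\item[$(*)$] On the interior of $\lambda(K)$, the spectral measures of $f$ for $H$ and for $H_0$ differ by $o(1)$ in total variation as $j_0\to\infty$.
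\end{itemize}
This suffices. Indeed, choose $f_1,\dots,f_N$ with Fourier supports in disjoint subsectors and with $\F^0_kf_i\ne0$ on $K$. By $(*)$ and polarization, their matrix of spectral densities for $H$ has rank $N$ outside a set of measure $o(1)$. The multiplicity does not depend on $j_0$, so it is at least $N$ almost everywhere on $\lambda(K)$.

All constants below are independent of $j_0$, and $R=2^j$ with $j\ge j_0$.

\smallskip
\emph{Step 1: the forward wave.} Let $V_j$ be the restriction of $V$ to $\{R\le t<2R,\ |y|\le2R\}$, and let $V_\infty=V-\sum V_j$. Put $V_j^\flat=\phi(j^4D_y)V_j$, where $\phi\in C_c^\infty(-2,2)$ is real, even and equal to $1$ on $[-1,1]$. Then $\|V_j^\flat\|_\infty=o(R^{-1}\log j)$, and $V_j^\flat=O(|y|^{-\infty})$ for $|y|\ge4R$. Let $\theta_j=\frac15-\frac1j$. Choose $\chi_j$ supported in $|\theta|\le\theta_j$, equal to $1$ for $|\theta|\le\theta_{j-1}+\frac12j^{-2}$, and with $|\partial^i\chi_j|\le C_ij^{2i}$.

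Let $a(t)=a^0:=\frac{\I\gamma_k}{4\pi}\F^0_kf$ for $t\le2^{j_0}$. For $R\le t\le2R$, let $a$ solve \eqref{oneway} with $h=1$, $W=V_j^\flat$ and $\chi_t=\chi_j$. Then $a(R)$ is supported in $|\theta|\le\theta_{j-1}$. Each application of $\V(t)$ enlarges a support by $O(j^{-4})$, and the remainder of the Dyson series after $j$ terms is $O((C\log j)^j/j!)$. Hence
\begin{equation}\label{supp}
\|a(t)\|_{L^2(|\theta|>\theta_{j-1}+Cj^{-3})}=O(R^{-\infty}),\qquad R\le t\le2R.
\end{equation}

In the variable $\eta$, the operator $\I\partial_\eta$ is transformed by $\Gamma_t$ into $y-t\tan\theta$. By \eqref{Vform}, its commutator with $\V(t)$ has norm $\lesssim t\|\partial_yV_j^\flat\|_\infty+j^2\|V_j^\flat\|_\infty\lesssim j^{-3}$. Moreover, $\|\partial_k\V(t)\|\lesssim\|\langle x\rangle V_j^\flat\|_\infty\lesssim\log j$. Integrating in $t$, we get
\begin{equation}\label{reg}
\|\partial_\theta a(t)\|\lesssim Rj^{-3},\qquad\|\partial_ka(t)\|\lesssim R\log j,\qquad t\le2R.
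\end{equation}
Define
\[
u(x):=\one_{t\ge2}\int\e^{\I kx\cdot\om}\se\,a(t,\theta)\rd\theta,\qquad
g_j(x):=V_j^\flat(x)\int\e^{\I kx\cdot\om}\se\,\chi_ja(t,\theta)\rd\theta ,
\]
and define $u^0$ like $u$, with $a^0$ in place of $a(t)$. Then $\|u(t,\cdot)\|\lesssim1$ and $\|(y-t\tan\theta)u(t,\cdot)\|\lesssim t(\log t)^{-3}$. Since $|\tan\theta|<1/4$ on the support of $a$, the operator $\pm(y-t\tan\theta)$ is bounded below by $Y/4$ on $\pm y\ge Y/2$ when $Y\ge t$. Localizing smoothly to these half-lines gives
\begin{equation}\label{cone}
\|u(t,\cdot)\|_{L^2(|y|\ge Y)}\lesssim Y^{-1}t(\log t)^{-3},\qquad Y\ge t\ge2 .
\end{equation}

\smallskip
\emph{Step 2: the deflected waves.} Let $\bn$ be one of $(\pm1,0)$, $(0,\pm1)$, and let $\varpi\in C_c^\infty$ be supported in $\xi\cdot\bn\ge|\xi|/2$. Subtracting the pole of the symbol of $R_0$ in the variable $\xi\cdot\bn$, we obtain
\begin{equation}\label{pole}
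R_0\varpi(D)G(x)=\frac{\I\gamma_k}{4\pi}\int\varpi(k\om)\e^{\I kx\cdot\om}\se\;\F_k^0\big(\one_{\{x':\,x'\cdot\bn<x\cdot\bn\}}G\big)\rd\theta+S_\varpi G(x).
\end{equation}
Here $S_\varpi$ is a Fourier multiplier with smooth symbol, each derivative of which is bounded in terms of finitely many derivatives of $\varpi$.

Let $\varpi_j(\xi)$ be $\chi_j(\arg\xi)$ times a fixed radial cutoff which equals $1$ near $|\xi|\in K$ and vanishes near $0$. By \eqref{pole}, $R_0f-u^0$ is rapidly decreasing. The integrated form of \eqref{oneway} becomes
\begin{equation}\label{LS}
u=u^0-\sum_{j\le J}\big(R_0\varpi_j(D)-S_{\varpi_j}\big)g_j\qquad\text{for }t<2^{J+1}.
\end{equation}
We claim that
\begin{equation}\label{vj}
v_j:=R_0\big(V_ju-\varpi_j(D)g_j\big)\quad\text{satisfies}\quad\|\one_{|x|\le11R}\,v_j\|_K=R^{1/2}O(j^{-\infty}).
\end{equation}
By \eqref{supp}, the source equals $(V_j-V_j^\flat)u+(1-\varpi_j(D))V_j^\flat u$ up to $O(R^{-\infty})$. We apply a partition of unity in $\xi$ and use \eqref{pole}. The frequencies away from the circle $|\xi|=k$ and the terms $S_\varpi$ contribute $O(j^CR^{-1/2})$. By Plancherel's theorem on the lines $x\cdot\bn=s$, it remains to show that
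\[
\F^0_k\big(\one_\Pi(V_j-V^\flat_j)u\big)\qquad\text{and}\qquad(1-\chi_j)\F^0_k\big(\one_\Pi V_j^\flat u\big),
\]
restricted to $\om\cdot\bn\ge\frac12$, are $O(j^{-\infty})$ in the norm $\|\cdot\|_K$, uniformly in the half-plane $\Pi=\{x\cdot\bn<s\}$. For $\bn=(1,0)$, the second expression is $O(R^{-\infty})$ by \eqref{supp}.

In the other cases we fix $A$, divide $[R,2R]$ into $j^A$ equal intervals, and freeze $a(t)$ on each of them. By \eqref{free} and \eqref{Vform}, this causes an error $O(j^{1-A})$. After the scaling $x\mapsto x/R$, each interval contributes operators of the form \eqref{born}, one for each matrix entry, applied to some $a(t_1)$.

Only pairs with $|\om-\om'|\gtrsim j^{-4}$ contribute to these operators. For $\bn\ne(1,0)$ this holds because $|\theta|\ge\pi/6$. For $\bn=(1,0)$ it holds because all cutoffs depend on $t$ alone, and $V_j-V_j^\flat$ has no $y$-frequencies below $j^{-4}$. By \eqref{HS} and $\rd k/\tau=\rd\tau/k$, the pairs with $|\om+\om'|\le j^{-4A}$ contribute $O(j^{1-2A})$ for each interval. We may therefore insert amplitudes which make these operators transversal Born operators.

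Finally, we discard the parts of all $V_i^\flat$ in $|y|>4t$, $t\ge Rt_0$, at the cost of $O(R^{-\infty})$. By \eqref{decay} and \eqref{reg}, Proposition \ref{key} now applies to a fixed multiple of $a$. Since $A$ is arbitrary, \eqref{vj} follows.

\smallskip
\emph{Step 3: the spectral measure.} Let $\rho\in C_c^\infty(\{\frac14<|x|<10\})$ equal $1$ for $\frac12\le|x|\le9$, and put $\rho_j=\rho(\cdot/R)$. A superscript $J$ denotes restriction of a potential to $[-2^{J+1},2^{J+1}]^2$. The function
\[
\tilde u:=R_0f-\sum_{j\le J}\big(R_0\varpi_j(D)g_j+\rho_jv_j\big)
\]
satisfies $(H_0+V^J-\lambda)\tilde u=f+F$, where, by \eqref{LS},
\begin{align*}
F={}&V_\infty^Ju+V^J(R_0f-u^0)\\
&-\sum_{j\le J}\Big(V^JS_{\varpi_j}g_j+V^J\rho_jv_j+(1-\rho_j)\varpi_j(D)g_j+[H_0,\rho_j]v_j\Big).
\end{align*}
By \eqref{vj} and elliptic regularity, the $j$-th summand has norm $R^{-1/2}O(j^{-\infty})$. By \eqref{free} and \eqref{reg}, its $k$-derivative has norm $O(R^{1/2}j^C)$. The same bounds hold for the part of $V^J(R_0f-u^0)$ in $R\le|x|<2R$. By \eqref{cone}, the part of $V^J_\infty u$ in this annulus has norm $\lesssim R^{-1/2}j^{-3}\log j$, and its derivative has norm $\lesssim R^{1/2}\log^2j$. Let $\F^J_k$ be the transform \eqref{density} for $V^J$. Lemma \ref{err}, applied to each piece with the best $S$, gives
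\[
\|\F^J_kF_k\|_K\lesssim\sum_{j\ge j_0}j^{-3/2}\log^2j=o(1),
\]
uniformly in $J$. On the other hand, $\tilde u=R_0(H_0-\lambda)\tilde u$, so that
\[
\F_k^J(f+F_k)=\F^0_k(H_0-\lambda)\tilde u=\F^0_kf-\sum_{j\le J}\chi_j\F^0_kg_j=\frac{4\pi}{\I\gamma_k}\,a(2^{J+1}).
\]
By unitarity of \eqref{oneway}, the right hand side has norm $\|\F^0_kf\|$. Hence $(*)$ holds for $H_0+V^J$, uniformly in $J$. The spectral measures converge weakly as $J\to\infty$, and $(*)$ follows for $H$.
\end{proof}

\begin{remark}
On a fixed interval $\lambda(K)$, the proof only requires that the quantity $\limsup|x|\,\|V(x)\|/\log\log|x|$ be smaller than a constant depending on $K$ and $m$. Theorem \ref{thm1} makes no assertion about embedded singular spectrum.
\end{remark}

\section{Sharpness of Theorem \ref{thm1}}\label{s3}

In this section we show that the exponent of $\log\log|x|$ in \eqref{decay} is optimal. For $a>1$ let $w_a(x)=(1+|x|)^{-1}(\log\log(20+|x|))^a$. Let $\mathcal Q$ be the set of real $q\in C^\infty(\R^2)$ with $|q|\le w_a$. It is a complete metric space in the $C^\infty_{\rm loc}$ topology.

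\begin{theorem}\label{thm2}
Let $a>1$ and $m\ge0$. For all $q$ in a dense $G_\delta$ subset of $\mathcal Q$, neither $-\Delta+q$ nor the Dirac operator with $V=\operatorname{diag}(q,0)$ has any absolutely continuous spectrum.
\end{theorem}

The potential consists of narrow waveguides which converge to distant foci, where the guided wave is reflected by the centrifugal barrier. The transverse profile is of Wigner--von Neumann type, and its envelope is a version of the zero mode of Jackiw and Rebbi \cite{JR}. Angularly periodic potentials which steer a wave into narrow channels also appear in \cite{BY}. The category argument follows Simon \cite{Si95}.

Put $\LL_k=-\Delta+gq-k^2$, where $g=1$ in the Schr\"odinger case and $g=\lambda+m\neq0$ in the Dirac case. In the latter we identify a scalar function $u$ with $(u,0)^t$. In both cases $(H-\lambda)N_k(D)u=\LL_ku$.

Let $[F]$ be the infimum of $\sum_i(S_i^{1/2}\|F_i\|_K+S_i^{-1/2}\|\partial_kF_i\|_K)$ over all $S_i\ge1$ and all finite decompositions $F=\sum c_i(k)F_i$ with $|c_i|\le1$ and $F_i$ as in Lemma \ref{err}. Then $\|\F_kF_k\|_K\lesssim[F]=[\overline F]$.

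\begin{proposition}\label{mirror}
Let $q_0,f\in C_c^\infty(\R^2)$ be real, and let $\eps,r_0>0$. There exist a real compactly supported $q_1$, with $|q_1|\le\eps w_a$ and $q_1=0$ for $|x|\le r_0$, a smooth real function $\vartheta$ on $K$, and compactly supported $u_k\in H^2$, such that for $q=q_0+q_1$
\[
\LL_ku_k=f\cos\vartheta(k)+F_k,\qquad[F]\lesssim\eps,\qquad|\{k\in K:|\cos\vartheta|<\sqrt\eps\}|\lesssim\sqrt\eps .
\]
The constants depend only on $K$ and $m$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mu_f^q$ be the spectral measure of $f$. Consider the set of $q\in\mathcal Q$ for which there is an open set $O$ with $|O|<\eta$ and $\mu_f^q(\lambda(K)\setminus O)<\eta$. This property is stable under strong resolvent convergence, so the set is open.

For $q$ as in Proposition \ref{mirror} we have $\cos\vartheta\,\F_kf=-\F_kF_k$. By \eqref{density}, $\mu^q_f$ then has mass $O(\eps)$ on $\{|\cos\vartheta|\ge\sqrt\eps\}$. Compactly supported $q_0$ are dense in $\mathcal Q$, $r_0$ is arbitrary, and $q_1$ may be mollified. Hence the set is also dense.

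We intersect these sets over countably many $f$, $K$, $\eta$, over both signs of $\lambda$, and over both operators. For the resulting $q$, all scalar functions lie in the singular subspace. In the Dirac case, the absolutely continuous subspace therefore consists of vectors $(0,v)^t$. Since it is invariant, $(D_1-\I D_2)v=0$ for a dense set of them, so $v=0$.
\end{proof}

To launch the wave into the guides for all $k$ at once, we need a control lemma. The conjugation in its proof is that of Duca and Nersesyan \cite{DN}, see also \cite{BP}. The polynomial approximation in the parameter is familiar from ensemble control \cite{LK}. For real $Q=Q(t,\varphi,y)$ put
\[
P_Q=-2\I k\partial_t-t^{-2}\partial_y^2+gQ ,
\]
acting in $\mathfrak h=L^2(K\times\T_\varphi\times\T_y)$, with normalized measure in $y$.

\begin{lemma}\label{control}
Let $\tau,\eps'>0$. Let $\Theta(k,\varphi)$ be smooth and real, and let $\Psi(k,y)$ be smooth with $\|\Psi(k,\cdot)\|=1$. There exist $t_*>0$, a real $Q\in C_c^\infty((t_*,\tau)\times\T^2)$ and a smooth real $c(k)$ such that the solution of $P_Q\psi=0$ with $\psi=\e^{\I\Theta}$ for $t\le t_*$ satisfies $\|\psi(\tau)-\e^{\I c}\Psi\|_{\mathfrak h}<\eps'$.
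\end{lemma}

\begin{proof}
With $s=-1/t$ and $\kappa=1/(2k)$, the equation reads $\I\partial_s\psi=\kappa(-\partial_y^2+gt^2Q)\psi$, and an arbitrarily long $s$-interval is available. Consider the semigroup generated by the phases $\e^{\I c(k)}$ and by $\exp(-\I s\kappa(-\partial_y^2+gU))$, where $s>0$ and $U(\varphi,y)$ is smooth and real. Let $\mathcal G$ be its strong closure in the unitary group. Piecewise constant controls can be smoothed, so it suffices to approximate $\Psi$ by elements of $\mathcal G\e^{\I\Theta}$.

Let $\mathcal B$ be the set of real $c\in C(K)$ with $\e^{\I cU}\in\mathcal G$ for all $U$. It is a closed subspace, and short pulses show that $\kappa g\in\mathcal B$. For $c\in\mathcal B$,
\[
\e^{-\I cU/\sqrt s}\,\e^{\I s\kappa\partial_y^2}\,\e^{\I cU/\sqrt s}\longrightarrow\e^{-\I\kappa c^2U_y^2}\qquad\text{strongly as }s\to0 .
\]
For $U=j^{-1}G\sin jy$ and $U=j^{-1}G\cos jy$, the two functions $U_y^2$ add up to $G^2+j^{-2}G_y^2$. Every smooth real function is of the form $G^2$ minus a constant. Hence $\kappa c^2\in\mathcal B$, and by polarization $\kappa\mathcal B$ is a closed algebra. It contains $4\kappa^2g$, which equals $1/\lambda$ or $1/(\lambda-m)$ and is thus injective and nowhere zero. By the Stone--Weierstrass theorem, $\mathcal G$ contains $\e^{\I G}$ for every continuous real $G(k,\varphi,y)$. By the Trotter formula, it contains the forward propagators of $-\kappa\partial_y^2+G(s,k,y)$ for smooth real $G$.

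It remains to pass from $1$ to $\sqrt{\rho_1}$ up to phases, where $\rho_1>0$ is a smooth normalized approximation of $|\Psi|^2$. Put $\rho=1-s+s\rho_1$ for $0\le s\le1$, and solve $\rho_s+2\kappa(\rho S_y)_y=0$ for a periodic function $S$. Then $\sqrt\rho\,\e^{\I S}$ solves the equation with $G=-S_s-\kappa S_y^2+\kappa(\sqrt\rho)_{yy}/\sqrt\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mirror}]
In polar coordinates $(r,\varphi)$, the outgoing solution of $(-\Delta+gq_0-k^2)u^0=f$ has the differentiable expansion $u^0=r^{-1/2}\e^{\I kr}(A_0(k,\varphi)+O(1/r))$. Choose smooth real $b,\Theta$ with $\|A_0-b\e^{\I\Theta}\|_{L^2(K\times\T)}\le\eps$. We shall then choose large $\beta,\tau$, next small $\delta,\eps'$, then a large integer $n$, and finally a large $R$.

\smallskip
\emph{Step 1: the transverse profile.} Fix $l$ with $1+1/l<a$. For $|z|<1$ and $|v|\le\frac12$ put $\mu(z)=2l\operatorname{sgn}(g)\,z(1-z^2)^{-l-1}$ and $\alpha=\operatorname{artanh}(vz)$, and let
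\[
(A,B)=\Big(\cosh\frac\alpha2,\ \sinh\frac\alpha2\Big)G,\qquad
G=(\cosh\alpha)^{1/2}\exp\Big(-g\int_0^z\mu\cosh\alpha\rd z'\Big).
\]
With $\mathcal D=z\partial_z+\frac12$ we have
\begin{equation}\label{profile}
A'+g\mu A-v\mathcal DB=0,\qquad-B'+g\mu B+v\mathcal DA=0 .
\end{equation}
Indeed, the combination of these equations with coefficients $B,-A$ is the derivative of the identity $2AB=vz(A^2+B^2)$. The combination with coefficients $A,B$ is $G'/G+g\mu\cosh\alpha-\frac12\alpha'\tanh\alpha=0$. All derivatives of $A,B$ in $z,v,k$ are $O(\exp(-c(1-z^2)^{-l}))$, and we extend $A,B$ by zero.

\smallskip
\emph{Step 2: one waveguide.} Write $x=(R-\rho\cos\theta,\rho\sin\theta)$, and put
\[
s=R-\rho,\qquad\nu=\beta R/n,\qquad\sigma=n^{-1}\sigma_0(s/R),\qquad z=\theta/\sigma .
\]
Here $\sigma_0(u)\le u$ is smooth and nondecreasing, equals $u$ for $u\le\frac18$, and is constant for $u\ge\frac14$. The guide $|z|<1$ lies in the sector $|\varphi|\le1/n$, and $s\le r\le2s$ there.

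Write the Hankel function as $H^{(2)}_\nu(k\rho)=(2/\pi p\rho)^{1/2}\e^{-\I\vartheta_\nu(k\rho)}$. By the Wronskian relation, $p=\partial_\rho[\vartheta_\nu(k\rho)]$. By Debye's expansion \cite{Ol}, $p$ tends to $(k^2-\nu^2/\rho^2)^{1/2}$ as $R\to\infty$, in $C^\infty$ as a function of $k$ and $\rho/R\in[\frac12,1]$. Put $v=p\rho^2\sigma_s/\nu$. Then $v=O(1/\beta)$, $v_s=O(1/\beta R)$, and $v=0$ for $s\ge R/4$. For $s\ge\tau n^2/2$ define
\begin{gather*}
Z=(p\rho)^{-1/2}\exp\Big(\I\int_0^sp\rd s'\Big),\qquad q=\frac{4\nu}{\rho^2\sigma}\,\mu(z)\sin2\nu\theta,\\
\Phi=\sigma^{-1/2}\Big(A\cos\nu\theta+\I B\sin\nu\theta-\frac{g\mu}{4\nu\sigma}(A\sin3\nu\theta-\I B\cos3\nu\theta)\Big).
\end{gather*}
Bessel's equation gives
\[
\LL_k(Z\Phi)=Z\big(-2\I p\,\Phi_s-\rho^{-2}(\partial_\theta^2+\nu^2)\Phi+gq\Phi+(p_s/p)\Phi_s-\Phi_{ss}\big).
\]
The terms of order $\nu\rho^{-2}\sigma^{-3/2}$ cancel. For the first harmonics this is \eqref{profile}, and for the third harmonics it is ensured by the last term of $\Phi$.

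We now set $q=0$ except where $|z|<1$ and $(1-z^2)^{-l}\le C_*\log\log s$. We fix $C_*$ so that $\mu^2(|A|+|B|)\lesssim(\log s)^{-2}$ on the discarded set. For $\rho\ge R/2$ we obtain
\[
|\LL_k(Z\Phi)|\lesssim\frac{|Z|}{\sigma^{1/2}}\Big(\frac1{\beta R}+\frac{n^2}{s^2}+\frac\beta{s\log^2s}\Big)\one_{|z|<1},\qquad|q|\lesssim\frac\beta s(\log\log s)^{1+1/l}.
\]
The three errors come from $v_s$, from the terms of lower order, and from the truncation. A $k$-derivative costs a factor $O(s)$. Summing over dyadic ranges $s\approx S$, we see that this region contributes $O(1/\beta+1/\tau+\beta/\log n)$ to $[\LL_k(Z\Phi)]$.

For $\rho\le R/2$, the function $\Phi$ is real and independent of $s$. The real part of $\e^{-\I\vartheta_\nu(kR)}Z\Phi$ is then $(\pi/2)^{1/2}J_\nu(k\rho)\Phi$. With $k_+=\max K$, we cut this function off smoothly in $\frac14\le k_+\rho/\nu\le\frac12$, and we set $q=0$ for $k_+\rho<\nu/4$. The cutoff error is exponentially small, since $|J_\nu(u)|\le(\e u/2\nu)^\nu$. The remaining error is at most $C_n|J_\nu(k\rho)|\sigma^{-1/2}R^{-1}(\log R)^{-2}$. Lommel's integral and Debye's expansion give $\int_0^RJ_\nu(k\rho)^2\rho\rd\rho\lesssim R$, and the same for $J_{\nu\pm1}$ and hence for $J_\nu'$. So this region contributes at most $C_n(\log R)^{-2}$, and $|q|\le C_nR^{-1}(\log\log R)^{1+1/l}$ there.

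\smallskip
\emph{Step 3: gluing.} Rotate the guide by the angles $\varphi_j=2\pi j/n$. Let $u^2$ be the sum of the rotated functions $Z\Phi$ with coefficients $n^{-1/2}b(k,\varphi_j)$. The supports are disjoint, so for large $n$ the error bounds of Step 2 hold for $u^2$, with an additional factor $1+\|b\|_\infty$.

Put $t=r/n^2$ and $y=n\varphi$. If first $R\to\infty$ and then $n\to\infty$, we have for $\tau\le t\le\tau+1$
\[
u^2=r^{-1/2}\e^{\I kr}\big(b(k,\varphi)\psi^{\rm g}(t,k,y)+o(1)\big),
\]
together with all derivatives in $t,k,y$. The function $\psi^{\rm g}$ is $2\pi$-periodic in $y$. For $|y|\le\pi$ it equals $k^{-1/2}\exp(-\I\beta^2t/2k-\I kty^2/2)$ times the bracket in $\Phi$, evaluated at $z=y$, $v=k/\beta$, $\nu\theta=\beta ty$ and $\nu\sigma=\beta t$. For large $\beta,\tau$, the factor $c_0(k)=\|\psi^{\rm g}(\tau,k,\cdot)\|^{-1}$ is bounded independently of $\beta,\tau$. We fix $\beta,\tau$ so large that the terms $1/\beta+1/\tau$ contribute at most $\eps$.

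Apply Lemma \ref{control} with $\Psi=c_0\psi^{\rm g}(\tau)$, and put $u^1=r^{-1/2}\e^{\I kr}b\,\psi(t,k,\varphi,n\varphi)$. Let $q_1=n^{-2}Q(t,\varphi,n\varphi)$ for $t\le\tau+\delta$, and let $q_1$ be the potential of the guides for $t>\tau+\delta$. For $t_*/4\le t\le\tau+\delta$,
\[
\LL_ku^1=n^{-2}r^{-1/2}\e^{\I kr}\big(bP_Q\psi+O(1/n)\big)=O(n^{-3}r^{-1/2}),
\]
which contributes $o(1)$, with $S=n^2$.

We pass from $u^0$ to $u^1$ by a smooth cutoff in $t_*/4\le t\le t_*/2$. With $S=t_*n^2$, this contributes $O(\eps)+o(1)$. We pass from $u^1$ to $\e^{\I c}c_0u^2$ by a cutoff $\chi(t)$ in $\tau\le t\le\tau+\delta$. With $\tilde\psi=\e^{\I c}c_0\psi^{\rm g}$, the error there is
\[
n^{-2}r^{-1/2}\e^{\I kr}\big(b\chi P_0\tilde\psi-2\I kb\chi'(\tilde\psi-\psi)+o(1)\big).
\]
By Duhamel's formula, $\|\tilde\psi(t)-\psi(t)\|_{\mathfrak h}\le\eps'+C\delta$. Since $(\varphi,n\varphi)$ equidistributes in $\T^2$, this layer contributes at most $C(\delta^{1/2}+\eps'\delta^{-1/2})+o(1)$, where $C$ depends only on $b,\beta,\tau$. We choose $\delta$ and then $\eps'$ to make this less than $\eps$.

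Let $u^+$ be the glued function, and put $\vartheta=-c(k)-\vartheta_\nu(kR)$. Let $u_k$ be $\operatorname{Re}(\e^{\I\vartheta}u^+)$, cut off near the foci as in Step 2. Since $\LL_k$, $f$ and $b$ are real, $\LL_ku_k=f\cos\vartheta+F_k$. For large $n$ and then large $R$, we have $[F]\lesssim\eps$, $|q_1|\le\eps w_a$ and $t_*n^2>r_0$. Finally $R/4\le|\vartheta'|\le2R$, which gives the bound on the measure.
\end{proof}

\section{Born operators and Killing fields}\label{s4}

In this section we determine which waves a Born operator can deflect for many values of $k$. We call a quantity \emph{negligible} if it is $O(h^\infty)$.

Put $\delta=h^{1/4}$, and let $\chi\in C_c^\infty(\R^2)$ satisfy $\sum_{i\in\Z^2}\chi(\cdot-i)=1$. A \emph{cell} is a pair $c=(x_c,\xi_c)\in\delta\Z^2\times\delta\Z^2$. For a Born operator $T$ with potential $W$, put
\[
W_c=\chi\Big(\frac{hD-\xi_c}\delta\Big)\Big(\chi\Big(\frac{x-x_c}\delta\Big)W\Big),\qquad\nu(c)=\|W_c\|_2^2 .
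\]
Then $\sum_c\nu(c)\lesssim\|W\|_2^2$. Let $T_c$ be the operator \eqref{born} with potential $W_c$, and let $T_\CC=\sum_{c\in\CC}T_c$. The kernel of $T_c$ is obtained from that of $T$ by inserting the two cutoffs, the first one being evaluated at $\xi=k(\om-\om')$. Only $O(1/h)$ cells matter.

If $|\xi_c|\ge h^{1/8}$ on $\CC$, then the functions $|hD|^{-1/2}W_c$ are orthogonal up to negligible terms, except for cells at distance $O(\delta)$. Since $\tau\ge1/\La$, the bound \eqref{HS} gives
\begin{equation}\label{HSc}
\|T_\CC\|_{\rm HS}^2\le\La\sum_{c\in\CC}\frac{\nu(c)}{|\xi_c|}+O(h^\infty).
\end{equation}

By a \emph{Killing field} we mean $X(x)=X(0)+sx^\perp$ with $|X(0)|+|s|\le\La$, independent of $k$. The function $\om\cdot X(x)$ is constant along lines with direction $\om$. We associate with $X$ the selfadjoint operator
\[
\X=k\om\cdot X(0)+s\ell,\qquad\ell=hD_\theta,
\]
in $L^2(\T)$. It multiplies $\e^{-\I kx\cdot\om/h}$ by $k\om\cdot X(x)$.

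\begin{lemma}\label{loc}
Let $S,S'\subset\R$ be Borel sets. Then $\one_S(\X)T_c\one_{S'}(\X)$ is negligible unless there is a point $(k,\theta,\theta')$ in the support of $b$ with
\[
k(\om-\om')=\xi_c+O(\delta),\qquad\operatorname{dist}(k\om\cdot X(x_c),S)\le h^{1/5},\qquad\operatorname{dist}(k\om'\cdot X(x_c),S')\le h^{1/5}.
\]
\end{lemma}

\begin{proof}
Localize $\theta$ and $\theta'$ smoothly to arcs of length $\delta$, and let $\mu$ be a value of $k\om\cdot X(x_c)$ on the first arc. Each application of $\X-\mu$ to the localized kernel gains a factor $\La(\delta+h/\delta)\le h^{1/5+1/21}$. The same holds in $\theta'$. The claim follows from the spectral theorem.
\end{proof}

\begin{lemma}\label{lin}
Let $\epsilon,\beta\ge h^{1/10}$, and let $S$ be an interval of length $\epsilon$. If $|\xi_c\wedge X(x_c)|\ge\beta$ for all $c\in\CC$, then
\[
\|T_\CC\one_S(\X)\|_K^2+\|\one_S(\X)T_\CC\|_K^2\le\La\epsilon/\beta .
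\]
\end{lemma}

\begin{proof}
We have $|\xi_c|\ge\beta/\La\ge h^{1/8}$. By Lemma \ref{loc} and \eqref{kin}, the cell $c$ contributes only if one of the numbers
\[
\pm\tfrac12\,\xi_c\cdot X(x_c)\pm\big(k^2-|\xi_c|^2/4\big)^{1/2}\,\frac{\xi_c\wedge X(x_c)}{|\xi_c|}
\]
lies within $\epsilon$ of $S$. This confines $k$ to a set of measure $\lesssim\epsilon|\xi_c|/\beta$. Apply \eqref{HSc} to the contributing cells and integrate over $k$.
\end{proof}

We record two consequences. Let $n=\lfloor L^{1/3}\rfloor$, and for $0\le l\le n$ put
\[
\epsilon_l=h^{1/10}\e^{l\sqrt L}\le h^{1/11},\qquad Q_l=\one\big(|\X^2-\tfrac14|>\epsilon_l\big).
\]

\begin{lemma}\label{cons}
Let $T$ be a Born operator.
\begin{itemize}
\item[\rm i)] For $l<n$, we have $\|Q_{l+1}T(1-Q_l)\|_K\le\La\e^{-\sqrt L/4}$.
\item[\rm ii)] If $|x_c|,|\xi_c|\ge1/\La$ on $\CC$ and $\rho\ge h^{1/10}$, then
\[
\|\one(|\ell|\le\rho)T_\CC\|_K+\|T_\CC\one(|\ell|\le\rho)\|_K\le\La\rho^{1/2}.
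\]
\end{itemize}
\end{lemma}

\begin{proof}
i) By \eqref{kin}, $|(k\om\cdot X)^2-(k\om'\cdot X)^2|\le2k|X|\,|\xi\wedge X|$. Put $\beta=\epsilon_l\e^{\sqrt L/2}$. By Lemma \ref{loc}, the cells with $|\xi_c\wedge X(x_c)|<\beta$ give a negligible contribution. Lemma \ref{lin} applies to the others.

ii) Take $X=x^\perp$, so that $\X=\ell$ and $\xi\wedge X=\xi\cdot x$. By \eqref{HSc} we may assume that $\rho$ is less than any fixed negative power of $L$. If $|k\om\cdot x_c^\perp|\le2\rho$, then the identity $\om\cdot\xi=|\xi|^2/2k$ gives $|\xi_c\cdot x_c|\ge1/\La$. The same holds with $\om'$ in place of $\om$. Now use Lemmas \ref{loc} and \ref{lin}.
\end{proof}

The next proposition is the rigidity property mentioned in the introduction. Its geometric core, the identity \eqref{pitot}, is a form of Pitot's theorem on quadrilaterals circumscribed about a circle.

\begin{proposition}\label{rigid}
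Let $T$ be a transversal Born operator and let $A>0$. There are at most $\La$ Killing fields $X_i$, and disjoint sets $\CC_i$ of cells with $|\xi_c|\ge1/\La$, such that
\[
\Big\|T-\sum_iT_{\CC_i}\Big\|_K\lesssim L^{-A}
\]
and $T_{\CC_i}Q_0$ is negligible, where $Q_0$ is formed with $X_i$.
\end{proposition}

\begin{proof}
We may assume that $|W|\le1$ and consider only cells with $|\xi_c|\ge1/\La$. Then
\begin{equation}\label{marg}
\nu\{c:x_c=x\}\lesssim\delta^2\qquad\text{for all }x.
\end{equation}
Put $\iota(\xi)=\xi/|\xi|^2$ and $\iota_c=\iota(\xi_c)$. Call two cells \emph{related} if $|(x_c-x_{c'})\cdot(\iota_c-\iota_{c'})|\le\La_0\delta$, and let $\mathcal N$ be the set of related pairs. Here $\La_0$ is a sufficiently large power of $L$, independent of $A$.

\smallskip
\emph{Step 1.} We show that, for every set $\CC$ of cells,
\begin{equation}\label{S4}
\int_K\|T_\CC\|^4\rd k\le\La_0\,(\nu\otimes\nu)(\mathcal N\cap\CC^2)+O(h^\infty).
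\end{equation}
The left hand side is at most the integral of $\operatorname{tr}(T_\CC T_\CC^*)^2$ against a smooth cutoff in $k$. We expand the trace into four cells $c_{12},c_{32},c_{34},c_{14}$, and we localize the four angles $\theta_i$ to arcs of length $\delta$. The phase is $-k\Phi/h$, where
\[
\Phi=x_{12}\cdot(\om_1-\om_2)-x_{32}\cdot(\om_3-\om_2)+x_{34}\cdot(\om_3-\om_4)-x_{14}\cdot(\om_1-\om_4).
\]
Since $h/\delta^2=h^{1/2}$, integration by parts in $k$ or in $\theta_i$ shows that a term is negligible unless $\Phi$ and $\nabla_\theta\Phi$ are $O(\delta)$ on its support.

Draw lines $1,2$ through $x_{12}$ and lines $3,4$ through $x_{34}$, with directions $\om_i$. By transversality, the bound on $\nabla_\theta\Phi$ implies that $x_{14}$ and $x_{32}$ lie within $\La\delta$ of the intersections of the corresponding lines. For exact intersections, with $d_{ij}=(\theta_i-\theta_j)/2$, we have
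\begin{equation}\label{pitot}
(x_{12}-x_{34})\cdot\big(\iota(\om_1-\om_2)-\iota(\om_3-\om_4)\big)=-\frac{\cos d_{14}\cos d_{32}}{2\sin d_{12}\sin d_{34}}\,\Phi .
\end{equation}
Indeed, both sides are linear in the offsets $x\cdot\om_i^\perp$ of the four lines. By symmetry it suffices to check the offsets $(1,0,0,0)$. In this case $x_{34}=0$, $x_{12}=-\om_2/\sin2d_{12}$, and
\[
\Phi=\frac{\sin d_{42}}{\cos d_{12}\cos d_{14}},\qquad\om_2\cdot\big(\iota(\om_1-\om_2)-\iota(\om_3-\om_4)\big)=\frac{\sin d_{42}\cos d_{32}}{\sin d_{34}} .
\]

Hence, in every non-negligible term, $c_{12}$ is related to $c_{34}$, and by symmetry $c_{32}$ is related to $c_{14}$. For fixed $k$, either of these pairs determines the arcs and the other two cells up to $\La$ choices. By \eqref{HS}, each term is bounded by
\[
\La\prod\nu(c_{ij})^{1/2}\le\La\big(\nu(c_{12})\nu(c_{34})+\nu(c_{32})\nu(c_{14})\big).
\]
This proves \eqref{S4}.

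\smallskip
\emph{Step 2.} Let $\eta=L^{-4A}/\La_0$, and suppose that $(\nu\otimes\nu)(\mathcal N\cap\CC^2)\ge\eta$. We show that there is a Killing field $X$ with
\begin{equation}\label{class}
\nu\{c\in\CC:|\iota_c-X(x_c)|\le\La\delta\}\gtrsim\eta^3 .
\end{equation}
For a triple of cells of $\CC$, consider the $\nu$-measure of the cells of $\CC$ related to all three. By H\"older's inequality, its integral with respect to $\nu^{\otimes3}$ is $\gtrsim\eta^3$. By \eqref{marg}, the triples whose positions span a triangle of area less than $\eta^{10}$ have measure $O(\eta^5)$. Hence there are three cells $(x_i,\iota_i)$ spanning an area at least $\eta^{10}$, and a set $\CC'\subset\CC$ of cells related to all three, with $\nu(\CC')\gtrsim\eta^3$.

Let $\beta_i(x)$ be the barycentric coordinates of this triangle, and put $Y(x)=\sum\beta_i(x)\iota_i$. For any vector $\iota$,
\[
\sum_i\beta_i(x)\,(x-x_i)\cdot(\iota-\iota_i)=\sum_i\beta_i(x)\,x_i\cdot\iota_i-x\cdot Y(x).
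\]
So the quadratic polynomial on the right is $O(\La\delta)$ on the $\delta$-squares around the points $x_c$, $c\in\CC'$. By \eqref{marg}, these squares cover an area $\gtrsim\eta^3$. The Remez inequality bounds the coefficients of a quadratic polynomial by $C|E|^{-2}$ times its supremum on a subset $E$ of a fixed disk. Thus the symmetric part of the linear part of $Y$ is $O(\La\delta)$, and $Y=X+O(\La\delta)$ with a Killing field $X$.

Since $(x-x')\cdot(X(x)-X(x'))=0$, we get $(x_c-x_i)\cdot(\iota_c-X(x_c))=O(\La\delta)$ for $c\in\CC'$ and $i=1,2,3$. Taking differences in $i$ gives \eqref{class}.

\smallskip
\emph{Step 3.} Starting from all cells, we remove sets of the form \eqref{class} as long as Step 2 applies. This stops after $O(\eta^{-3})$ steps, and \eqref{S4} bounds the remainder. Finally, $k\om'\cdot\iota(k(\om-\om'))=-\frac12$. Hence $k\om'\cdot X(x_c)=-\frac12+O(\La\delta)$ on each removed set, and Lemma \ref{loc} gives the last assertion.
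\end{proof}

\section{Proof of Proposition \ref{key}}\label{s5}

In this final section we show that the waves singled out by Proposition \ref{rigid} cannot have come from the origin.

By that proposition, it suffices to prove $\|T_\CC a(t_1)\|_K=O(L^{-\infty})$ for one of the sets $\CC=\CC_i$, with field $X$. By \eqref{HSc}, $\|T_\CC\|^2\le\La_1$ for a power $\La_1$ of $L$. Let $w$ be the solution of \eqref{oneway} with $w(t_1)=\La_1^{-1}T_\CC^*T_\CC a(t_1)$. Then $\|w\|\le1$, $w$ is supported in $|\theta|\le1/4$, and
\begin{equation}\label{dual}
\|T_\CC a(t_1)\|^2=\La_1\langle a(t_0),w(t_0)\rangle .
\end{equation}

For an interval $J$, put $T_J=\int_J\V(t)\rd t$ and $\A(J)=C\int_JM\rd t/t$, with a large constant $C$. We have $\|W\|_2^2\lesssim M^2\log(1/t_0)$. Hence $T_J$ is a sum of at most $\La$ Born operators.

\begin{lemma}\label{iter}
Let $t_0\le t'<t_1$, $\A=\A([t',t_1])$ and $\eps>0$. Let $P_0,\dots,P_n$ be orthogonal projections, possibly depending on $k$. Suppose that for $l<n$, all $J\subset[t',t_1]$ and all $t\in[t',t_1]$,
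\[
\|P_lw(t_1)\|_K\le\eps,\qquad\|P_lT_Jw(t)\|_K\le\A(J)\|P_{l+1}w(t)\|_K+\eps .
\]
Then $\|P_0w(t')\|_K\lesssim\e^{2\A}\eps^{1/2}+\A^n/n!$.
\end{lemma}

\begin{proof}
We may assume $\eps\le1$. Choose $N\approx\eps^{-1/2}$ and points $t_1=s_0>\dots>s_N=t'$ such that the intervals $J_i=[s_{i+1},s_i]$ have $\A(J_i)=\A/N$. Then $w(s_{i+1})=w(s_i)+\I T_{J_i}w(s_i)+O(\A^2/N^2)$. Hence $z_l(i)=\|P_lw(s_i)\|_K$ satisfies
\[
z_l(i)\le C(1+\A^2)\eps^{1/2}+\frac\A N\sum_{i'<i}z_{l+1}(i').
\]
Iterate this $n$ times and use $z_n\lesssim1$.
\end{proof}

\begin{lemma}\label{two}
Let $t_2$ be a fixed negative power of $L$. For small $h$ the following hold:
\begin{itemize}
\item[\rm i)] $\|Q_nw(t)\|_K\le\exp(-L^{1/4})$ for $t_0\le t\le t_1$;
\item[\rm ii)] $\|\one(|\ell|\le\rho)w(t_2)\|_K\le\exp(\log^3L)\,\rho^{1/4}$ for $t_0\le\rho\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The vector $Q_0w(t_1)$ is negligible. By Lemma \ref{cons} i), Lemma \ref{iter} applies with $P_l=Q_{n-l}$ and $\eps=\La\e^{-\sqrt L/4}$. Since $\A\le L^{1/5}$ and $n=\lfloor L^{1/3}\rfloor$, the claim follows.

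ii) Take $P_l=\one(|\ell|\le\rho+lh^{1/30})$, so that $P_l\le\one(|\ell|\le2\rho)$. By Lemma \ref{cons} ii), $\|P_lw(t_1)\|_K\le\La\rho^{1/2}$. Let $\psi\in C_c^\infty(\{|\xi|<2\})$ equal $1$ for $|\xi|\le1$, and put $\xi_*=(1+20\sup_{|x|\le11}|X|)^{-1}$. We split $T_J=T'+T''+T'''$ by inserting the amplitudes
\[
\psi(h^{-1/20}\xi),\qquad\psi(\xi/\xi_*)-\psi(h^{-1/20}\xi),\qquad1-\psi(\xi/\xi_*),
\]
where $\xi=k(\om-\om')$. By Fourier inversion, each piece is a superposition of unitary conjugates of $T_J$, so its norm is at most $\A(J)$.

By Lemma \ref{loc}, $P_lT'(1-P_{l+1})$ is negligible. By Lemma \ref{cons} ii), $\|P_lT'''\|_K\le\La\rho^{1/2}$ for $J\subset[t_2,t_1]$. A cell contributing to $T''(1-Q_n)$ has $|k\om'\cdot X|\ge\frac25$ and $|\xi\cdot X|\le\frac1{10}$. By \eqref{kin}, it then satisfies $|\xi_c\wedge X(x_c)|\gtrsim h^{1/20}$. Lemma \ref{lin} and i) now give $\|T''w(t)\|_K\le\La\exp(-L^{1/4})\le\rho^{1/2}$. Thus Lemma \ref{iter} applies with $t'=t_2$, $\eps=\La\rho^{1/2}$ and $\A=O(\log^2L)$.
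\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: two families of rays.} Let $\eta$ be an arbitrary negative power of $L$. Let $K'$ be the set of $k\in K$ with $|k|X(0)|-\frac12|\ge\eta$, so that $|K\setminus K'|\lesssim\eta$. Fix $k\in K'$. We work in the disk $|x|\le10t_2$, where $t_2$ is a sufficiently high negative power of $L$. Put
\[
q(x,\theta)=(k\om\cdot X(x))^2-\tfrac14 .
\]
If $k|X(0)|<\frac12$, then $|q|\gtrsim\eta$. Otherwise
\[
q=-k^2|X|^2\sin(\theta-\theta_+)\sin(\theta-\theta_-),\qquad\theta_\pm=\arg X\pm\arccos\frac1{2k|X|}.
\]
The zeros $\theta_\pm$ are $1/\La$ apart modulo $\pi$, and $|\nabla\theta_\pm|\le\La$, with $\La$ independent of $t_2$.

We keep the zeros of $q$ which lie in $[-\frac12,\frac12]$ at $x=0$. If there are fewer than two, we add constant functions with values in this interval, at distance at least $\frac14$ from the other function. This gives two functions $\theta_1<\theta_2$, each constant along the lines in its own direction. Their graphs contain all zeros of $q$ with $|\theta|\le\frac25$. Put
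\[
v_j=\tan\theta_j,\quad v_*=v_2(0)-v_1(0),\quad\mathcal D_j=\partial_t+v_j\partial_y,\quad\alpha=y-tv_1,\quad\beta=tv_2-y .
\]
Then $1/\La\le v_*\le2$ and $\mathcal D_jv_j=0$. By the choice of $t_2$,
\begin{equation}\label{char}
\mathcal D_1\alpha=\mathcal D_2\beta=0,\qquad\mathcal D_1\beta,\ \ \mathcal D_2\alpha,\ \ (\alpha+\beta)/t\ \in[v_*/2,\,2v_*].
\end{equation}

\smallskip
\emph{Step 2: a transport inequality.} Let $\psi_1(\theta)+\psi_2(\theta)=1$ be a smooth partition of $[-1,1]$ on the scale $v_*$, with $\psi_j=1$ near the range of $\theta_j$. For $t_0\le t\le t_2$ put $u=\Gamma_tw(t)$ and $u_j=\Gamma_t\psi_jw(t)$.

Call a symbol $g(y,\theta)$ \emph{tame} if it is supported in $|y|\le5t_2$ and each of its derivatives is bounded by a power of $1/t_0$. Since $1/t_0=h^{-o(1)}$, the semiclassical composition formula and Egorov's theorem \cite{Zw} hold for tame symbols with errors $O(ht_0^{-C})$. Under $\Gamma_t$, the operators $\ell$ and $\X$ acquire the principal symbols $k\om\cdot x^\perp$ and $k\om\cdot X(x)$.

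If a tame symbol $g$ vanishes on both graphs $\theta=\theta_j(t,y)$, then $g/q$ is tame for $|\theta|\le\frac13$. Factoring out $\X^2-\frac14$ and splitting $w=Q_nw+(1-Q_n)w$, we obtain
\begin{equation}\label{vanish}
\|\operatorname{Op}(g)u\|\lesssim t_0^{-C}\big(\|Q_nw(t)\|+h^{1/11}\big).
\end{equation}
We write $\E$ for errors of this size and for their integrals in $t$. By Lemma \ref{two} i), $\int_{K'}\E\rd k=O(t_0^\infty)$.

Let $\varphi_1,\varphi_2$ be real tame functions of $(t,y)$. We claim that
\begin{equation}\label{transport}
\frac{\rd}{\rd t}\sum_j\int\varphi_j|u_j|^2\rd y\ge\int\Big(\sum_j(\mathcal D_j\varphi_j)|u_j|^2-\frac{2C_1M}t|\varphi_1-\varphi_2|\,|u_1||u_2|\Big)\rd y-\E ,
\end{equation}
where $C_1$ depends only on $K$ and $m$. Indeed, by \eqref{Vform},
\[
\partial_tu=\frac{\I}{h}\,(k\cos\theta)\,u-\frac{\I\gamma_k}{2k}B^*WBu .
\]
The commutator of $\varphi_j$ with the first term has the symbol $\tan\theta\,\partial_y\varphi_j$. By \eqref{vanish}, we may replace $\tan\theta$ by $v_j$ when it acts on $u_j$. Similarly, we may replace $\psi_j^2$ by $\psi_j$, and $Bu_j$ by $B_ju_j$ on the supports of the weights, where $B_j(x)$ is the symbol of $B$ at $\theta_j(x)$. Up to $\E$ and a sign, the potential therefore contributes
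\[
\frac{\gamma_k}k\operatorname{Im}\sum_{i,j}\int\varphi_j\,(B_j^*WB_i)\,u_i\overline{u_j}\rd y .
\]
Since $W$ is Hermitian, the diagonal terms are real, and the other two combine to a multiple of $\varphi_1-\varphi_2$. This proves \eqref{transport}.

\smallskip
\emph{Step 3: monotone weights.} Put $\rho=t_0^{1/2}$ and $t_3=\rho/v_*\in[t_0,t_2]$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,-2]$ and $\zeta=1$ on $[-1,\infty)$. The function $Z=\zeta(\alpha/\rho)\zeta(\beta/\rho)$ is tame, and $\mathcal D_jZ\ge0$ by \eqref{char}. At $t=t_0$ it equals $1$ for $|y|\le\rho/2$. Hence \eqref{transport} with $\varphi_1=\varphi_2=Z$ gives
\begin{equation}\label{first}
\int_{|y|\le\rho/2}|u(t_0)|^2\rd y\le2\sum_j\int Z|u_j(t_3)|^2\rd y+\E .
\end{equation}

On $[t_3,t_2]$ we use different weights. Let $\mu=200C_1M+1$ and $\kappa=\e^{-\mu}/(8\mu)$. We fix $\eps_0$ so small that $\kappa\ge L^{-1/20}$ for small $h$. On the support of $Z$, define $S=\alpha+\beta+6\rho$, and define $\vartheta\in(0,\frac\pi2)$ by $\sin^2\vartheta=(\beta+3\rho)/S$. Put
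\begin{gather*}
f(\vartheta)=\e^\mu+\sinh\big(\mu(\vartheta-\tfrac\pi4)\big)+\mu^{-1}\tan\vartheta\ge1,\\
\varphi_1=ZS^{-\kappa}f(\vartheta),\qquad\varphi_2=ZS^{-\kappa}f(\tfrac\pi2-\vartheta).
\end{gather*}
We have $\partial_\beta(S^{-\kappa}f)=S^{-\kappa-1}(\frac12f'\cot\vartheta-\kappa f)$, and
\[
\kappa f\le2\kappa\e^\mu(\tan\vartheta+\cot\vartheta)\le\tfrac14f'\cot\vartheta .
\]
By \eqref{char} and the symmetry between $\alpha$ and $\beta$, it follows that
\[
\mathcal D_1\varphi_1\ge\frac{v_*Z}{8S^{1+\kappa}}f'(\vartheta)\cot\vartheta,\qquad
\mathcal D_2\varphi_2\ge\frac{v_*Z}{8S^{1+\kappa}}f'(\tfrac\pi2-\vartheta)\tan\vartheta .
\]
Moreover,
\[
f'(\vartheta)f'(\tfrac\pi2-\vartheta)\ge\mu^2\cosh^2\big(\mu(\vartheta-\tfrac\pi4)\big)+\tan^2\vartheta+\cot^2\vartheta\ge\frac{\mu^2}8\big(f(\vartheta)-f(\tfrac\pi2-\vartheta)\big)^2 .
\]
Since $S\le8v_*t$ for $t\ge t_3$, we conclude that
\[
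(\mathcal D_1\varphi_1\cdot\mathcal D_2\varphi_2)^{1/2}\ge\frac\mu{200\,t}\,|\varphi_1-\varphi_2| .
\]
Thus the integrand on the right of \eqref{transport} is nonnegative. At $t=t_3$ we have $\varphi_j\ge(8\rho)^{-\kappa}Z$. Together with \eqref{first}, this yields
\begin{equation}\label{second}
\int_{|y|\le\rho/2}|u(t_0)|^2\rd y\lesssim\rho^\kappa\sum_j\int\varphi_j|u_j(t_2)|^2\rd y+\E .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} At $t=t_2$ we have $\varphi_1\le\La(|\alpha|+\rho)^{-1/2}$ and $\varphi_2\le\La(|\beta|+\rho)^{-1/2}$. On the two graphs, the symbol of $\ell$ equals $-k\alpha\cos\theta_1$ and $k\beta\cos\theta_2$, respectively. By \eqref{vanish}, the symbol $(\ell^2+\rho^2)^{-1/8}$ acts on $u_j$, locally in $y$, like its restriction to the $j$-th graph. Hence
\[
\sum_j\int\varphi_j|u_j(t_2)|^2\rd y\le\La\,\|(\ell^2+\rho^2)^{-1/8}w(t_2)\|^2+\E .
\]
By Lemma \ref{two} ii) and a dyadic decomposition in $|\ell|$, the integral of the right hand side over $K'$ is at most $\La\exp(2\log^3L)$. On the other hand, $\rho^\kappa\le\exp(-\frac12L^{1/20})$. So \eqref{second} gives
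\[
\int_{K'}\int_{|y|\le\rho/2}|\Gamma_{t_0}w(t_0)|^2\rd y\rd k=O(L^{-\infty}).
\]

By hypothesis iii), $\|y\,\Gamma_{t_0}a(t_0)\|\lesssim t_0$. The part of $\Gamma_{t_0}a(t_0)$ in $|y|>\rho/2$ therefore has norm $O(\rho)$. Integrating \eqref{dual} over $K$, we obtain
\[
\|T_\CC a(t_1)\|_K^2\lesssim\La_1\big(\eta+O(L^{-\infty})\big).
\]
Since $\La_1$ does not depend on $\eta$, and $\eta$ is an arbitrary negative power of $L$, the proposition follows.
\end{proof}

\end{document}
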